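# The Laplace Spectrum and the Rank of a Homogeneous Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that isospectral compact homogeneous Riemannian manifolds $G/H$ and $G'/H'$ satisfy $\operatorname{rank}G-\operatorname{rank}H=\operatorname{rank}G'-\operatorname{rank}H'$. In particular, the spectrum of a homogeneous manifold determines whether its Euler characteristic vanishes, and the spectrum of any left invariant metric on a compact Lie group determines the rank of the group. Among two-step nilmanifolds, the spectrum determines the index of the Lie algebra and the first Betti number.

## §1 Introduction

Let $(M,g)$ be a closed, connected Riemannian manifold. Its *spectrum* is the sequence $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ of eigenvalues of the Laplacian on functions. Manifolds with the same spectrum are *isospectral*. A quantity is *audible* in a class of manifolds if it takes equal values on any two isospectral members of the class.

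Very little topology is known to be audible. The dimension is, and so is the Euler characteristic of a surface [MS]. Homogeneity alone does not force much rigidity. Schueth [Sc] found isospectral deformations of left invariant metrics on compact Lie groups, and Sutton [S1] found isospectral normal homogeneous spaces that are not locally isometric. An, Yu and Yu [AYY] then produced simply connected, isospectral homogeneous spaces with different second homotopy groups. Recently, Colantonio and Lauret [CL] showed that even isospectral spherical space forms can have different fundamental groups.

The positive results concern restricted families, such as metrics near a bi-invariant one [GSS], homogeneous metrics on rank one symmetric spaces [BLP], and three-manifolds [LSS]. Two results bear directly on the rank. Subgroups with the same dimension datum have the same rank [LP], and this covers the examples of [S1] and [AYY]. Also, Sutton [S2] used the wave trace to recover the rank of a compact Lie group from the spectrum of a *generic bi-invariant* metric. This leaves open whether the rank can be heard for an arbitrary invariant metric. For such a metric, neither the eigenvalues nor the closed geodesics can be computed in general.

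The main purpose of this paper is to settle that question.

**Theorem A.** *Let $G/H$ and $G'/H'$ be connected homogeneous spaces of compact Lie groups, with arbitrary invariant metrics. If they are isospectral, then*
$$\operatorname{rank}G-\operatorname{rank}H=\operatorname{rank}G'-\operatorname{rank}H'.$$
*The same holds for their quotients by finite groups of isometries acting freely.*

The difference of the ranks is a homotopy invariant, and it is zero exactly when the Euler characteristic is nonzero. We know of no earlier topological invariant, apart from the dimension, that was proved audible among all compact homogeneous manifolds.

The method also applies to nilmanifolds. Isospectral two-step nilmanifolds can have nonisomorphic fundamental groups [GW] and nonisomorphic Lie algebras [G]. Nevertheless, we have the following.

**Theorem B.** *Isospectral two-step Riemannian nilmanifolds have the same first Betti number, and their Lie algebras have the same index.*

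Both theorems compare two members of the stated class. We make no claim about an arbitrary manifold isospectral to one of them.

The rank and the index are read from a single spectral quantity $\delta(M)$.

**Table I: Values of $\delta$**

| Manifold | Metric | $\delta$ |
|---|---|---|
| compact Lie group $G$ | any left invariant | $\operatorname{rank}G$ |
| $\Gamma\backslash G/H$, with $G$ compact and $\Gamma$ finite | any $G$-invariant | $\operatorname{rank}G-\operatorname{rank}H$ |
| two-step nilmanifold $\Gamma\backslash N$ | any left invariant | index of $\mathfrak n$ |

The idea is that, for a metric with algebraic coefficients, the volume of $G/H$ is an algebraic multiple of a power of $\pi$, and the exponent involves the ranks. Transcendental coefficients can hide this exponent. We show that their contribution can be measured by applying a derivation of the field $\mathbf R$ to the eigenvalues.

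The transcendence of $\pi$ has been used before to separate spectra. Gornet [Gt] combined it with the Kirillov decomposition to distinguish the one-form spectra of explicit nilmanifolds with rational metrics. Derivations of $\mathbf R$ are a classical tool in the theory of scissors congruence [J].

Section 2 fixes notation. In Section 3 we define $\delta$ and prove Theorem A. Section 4 treats the index of a nilmanifold and gives examples. The first Betti number requires a separate computation, which is in the Appendix.

## §2 Background and Notation

All manifolds are closed and connected, and $n$ denotes the dimension. Put $Z(t)=\sum_j e^{-t\lambda_j}$. As $t\to0$,
$$Z(t)\sim(4\pi t)^{-n/2}\operatorname{Vol}(M),\qquad t\sum_j\lambda_je^{-t\lambda_j}\sim\frac n2\,Z(t).\tag{2.1}$$
Thus $n$ and the volume are determined by the spectrum.

We need the following standard variation formulas (see [Gi], Chapter 1).

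**Proposition 2.2.** *Let $h$ be a symmetric contravariant two-tensor on $(M,g)$. For small $\varepsilon$, let $g_\varepsilon$ be the metric whose dual is $g^*+\varepsilon h$. Suppose that the volume density of each $g_\varepsilon$ is a constant multiple of that of $g$. Then $\operatorname{tr}_gh$ is constant and $\Delta_\varepsilon=\Delta+\varepsilon P$, where $\langle Pf,f\rangle=\int_Mh(df,df)$. Moreover:*

(a) *$\frac d{d\varepsilon}\big|_0\operatorname{Tr}e^{-t\Delta_\varepsilon}=-t\operatorname{Tr}(Pe^{-t\Delta})$. The same holds on any closed subspace that reduces all the $\Delta_\varepsilon$.*

(b) *$\displaystyle\lim_{t\to0}\ t\operatorname{Tr}(Pe^{-t\Delta})/Z(t)=\tfrac12\operatorname{tr}_gh$.*

Part (a) is Duhamel's formula. Part (b) is the leading term
$$\operatorname{Tr}(Pe^{-t\Delta})=(2\pi)^{-n}\int_{T^*M}h(\xi,\xi)e^{-t|\xi|^2}+o(t^{-n/2-1}).$$

Let $K$ be the field of real algebraic numbers. A *derivation* of $\mathbf R$ is an additive map $\partial:\mathbf R\to\mathbf R$ with $\partial(xy)=x\,\partial y+y\,\partial x$. No continuity is assumed. Every derivation vanishes on $K$, and its values on a transcendence basis may be prescribed freely. Since $\pi$ is transcendental, we may fix once and for all a derivation with
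$$\partial\pi=\pi.$$

We apply $\partial$ to matrices entry by entry. If $R$ is a rational function over $K$ of the entries of a matrix $A$, and $R$ is defined at $A$, then the Leibniz rule gives
$$\partial\big(R(A)\big)=\frac d{d\varepsilon}\Big|_0R(A+\varepsilon\,\partial A).\tag{2.3}$$
In particular, $\partial(\det A)/\det A=\operatorname{tr}(A^{-1}\partial A)$.

A subset of $\mathbf R^m$ is *$K$-definable* if it is a Boolean combination of sets given by polynomial inequalities with coefficients in $K$. We use two consequences of the Tarski–Seidenberg theorem ([BCR], Chapter 5). A set described by a first-order formula in terms of $K$-definable sets is $K$-definable. Also, every nonempty $K$-definable set contains a point of $K^m$. It follows that a $K$-definable linear subspace has a basis in $K^m$, which we call a *$K$-basis*.

Let $G$ be a compact Lie group, not necessarily connected, and let $H$ be a closed subgroup. Choose an $\operatorname{Ad}(H)$-invariant complement $\mathfrak p$ to $\mathfrak h$ in $\mathfrak g$, with basis $X_1,\dots,X_n$. An invariant metric on $G/H$ is an $\operatorname{Ad}(H)$-invariant inner product on $\mathfrak p$. Let $A=(A^{ij})$ be the inverse of its Gram matrix. On right $H$-invariant functions on $G$, the Laplacian is
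$$\Delta=-\sum A^{ij}X_iX_j,\tag{2.4}$$
because left invariant vector fields are skew-adjoint for Haar measure.

Now let $N$ be a simply connected nilpotent Lie group of step at most two, with Lie algebra $\mathfrak n$ and a lattice $\Gamma$. A left invariant metric makes $\Gamma\backslash N$ a *two-step Riemannian nilmanifold*. The $\mathbf Q$-span of $\log\Gamma$ is a rational form of $\mathfrak n$. We take a basis $X_1,\dots,X_n$ in it and define $A$ as before. Then (2.4) holds, and
$$\operatorname{Vol}(\Gamma\backslash N)\in\mathbf Q\cdot(\det A)^{-1/2}.\tag{2.5}$$
See [CG], Chapter 5.

For $\tau\in\mathfrak n^*$, let $\Omega_\tau$ be the matrix $\big(\tau([X_i,X_j])\big)$, and let $\mathfrak n_\tau$ be its kernel. The *index* of $\mathfrak n$ is $\min_\tau\dim\mathfrak n_\tau$. Write the nonzero eigenvalues of $A\Omega_\tau$ as $\pm id_1,\dots,\pm id_r$, where $d_j>0$ and $r=r(\tau)$. Let $u$ be the squared norm of the restriction of $\tau$ to $\mathfrak n_\tau$.

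**Proposition 2.6 (Pesce [P]).** *There is a decomposition $L^2(\Gamma\backslash N)=\bigoplus_{\tau\in\mathcal T}m(\tau)\mathcal H_\tau$ into irreducible representations, independent of the metric, in which every $\tau\in\mathcal T$ is integer valued on $\log\Gamma\cap\mathfrak n_\tau$. The eigenvalues of $\Delta$ on $\mathcal H_\tau$ are*
$$\lambda=4\pi^2u+2\pi w,\qquad w=\sum_{j=1}^r(2k_j+1)d_j,\qquad k\in\mathbf Z_{\ge0}^r.$$

The rational subalgebra $[\mathfrak n,\mathfrak n]$ lies in $\mathfrak n_\tau$. Hence, for $\tau\in\mathcal T$, the matrix $\Omega_\tau$, the subspace $\mathfrak n_\tau$ and the functional $\tau|_{\mathfrak n_\tau}$ are all rational.

## §3 A Spectral Formula for the Rank

**Definition 3.1.** For a Riemannian manifold $M$, put
$$S(t)=\sum_j(\partial\lambda_j)\,e^{-t\lambda_j},\qquad
\delta(M)=2\,\frac{\partial\operatorname{Vol}(M)}{\operatorname{Vol}(M)}-n+2\lim_{t\to0}\frac{t\,S(t)}{Z(t)}.$$
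We say that $\delta(M)$ is defined if the series converges absolutely for all $t>0$ and the limit exists.

By (2.1), $\delta(M)$ depends only on the spectrum of $M$.

**Theorem 3.2.** *Let $G$ be a compact Lie group, and let $G/H$ be a connected homogeneous space with a $G$-invariant metric. Let $\Gamma\subset G$ be a finite subgroup acting freely on $G/H$, and put $M=\Gamma\backslash G/H$. Then $\delta(M)$ is defined, and*
$$\delta(M)=\operatorname{rank}G-\operatorname{rank}H.$$

**Remark.** The unit sphere has integer eigenvalues, so $S=0$. The volumes of $S^{2k}$ and $S^{2k-1}$ are rational multiples of $\pi^k$. Thus $\delta(S^{2k})=0$ and $\delta(S^{2k-1})=1$, in agreement with the theorem.

**Proof of Theorem 3.2.**

Embed $G$ in some $O(\ell)$, and put $B(X,Y)=-\operatorname{tr}(XY)$ on $\mathfrak{so}(\ell)$. We use three lemmas, which are proved below.

**Lemma 3.3.** *Let $L\subset O(\ell)$ be a $K$-definable closed subgroup. Every closed subgroup of $L$ is conjugate in $L$ to a $K$-definable one.*

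Apply this first to $G\subset O(\ell)$, and then to $H\subset G$ and to $\Gamma\subset G$. Conjugating $H$ changes only the base point, and conjugating $\Gamma$ replaces $M$ by an isometric manifold. So we may assume that $G$, $H$ and $\Gamma$ are $K$-definable.

The Lie algebra $\mathfrak g$ is then $K$-definable, since it consists of the $X$ with $\operatorname{dist}(1+sX,G)=o(s)$. The same holds for $\mathfrak h$, and hence for its $B$-orthogonal complement $\mathfrak p$ in $\mathfrak g$. The Gram–Schmidt process stays within $K$, so $\mathfrak p$ has a $B$-orthonormal $K$-basis $X_1,\dots,X_n$. We use this basis to define $A$.

Let $\mathcal S$ be the space of symmetric matrices $C$ for which $\sum C^{ij}X_i\otimes X_j$ is $\operatorname{Ad}(H)$-invariant. It is $K$-definable, so it has a $K$-basis $C_1,\dots,C_s$. Writing $A=\sum a_\nu C_\nu$ with real $a_\nu$, we get
$$\partial A=\sum(\partial a_\nu)C_\nu\in\mathcal S.$$
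Thus $A+\varepsilon\,\partial A$ defines a $G$-invariant metric for small $\varepsilon$. Proposition 2.2 applies, with
$$P=-\sum(\partial A)^{ij}X_iX_j,\qquad \operatorname{tr}_gh=\operatorname{tr}(A^{-1}\partial A).$$

**Lemma 3.4.** *There is a constant $c$ such that $|\partial\lambda_j|\le c\lambda_j$ for all $j$, and $S(t)=\operatorname{Tr}(Pe^{-t\Delta})$.*

**Lemma 3.5.** *For every closed subgroup $L\subset O(\ell)$, the volume of $L$ with respect to $B$ lies in $K\cdot\pi^{(\dim L+\operatorname{rank}L)/2}$.*

By Lemma 3.4 and Proposition 2.2(b),
$$\lim_{t\to0}\frac{tS(t)}{Z(t)}=\frac12\operatorname{tr}(A^{-1}\partial A).$$

Put $e=\operatorname{rank}G-\operatorname{rank}H$. The metric induced by $B$ gives $G/H$ the volume $\operatorname{Vol}_B(G)/\operatorname{Vol}_B(H)$. By Lemma 3.5,
$$\operatorname{Vol}(M)=\frac{\operatorname{Vol}_B(G)}{|\Gamma|\operatorname{Vol}_B(H)}(\det A)^{-1/2}=\kappa\,\pi^{(n+e)/2}(\det A)^{-1/2}$$
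for some nonzero $\kappa\in K$. Therefore
$$\frac{\partial\operatorname{Vol}(M)}{\operatorname{Vol}(M)}=\frac{n+e}2-\frac12\operatorname{tr}(A^{-1}\partial A).$$
The two terms involving $A$ cancel in Definition 3.1, and $\delta(M)=e$. It remains to prove the lemmas.

**Proof of Lemma 3.3.**

Let $J$ be a closed subgroup of $L$. Let $O(\ell)$ act by right translation on real polynomials in the entries of an $\ell\times\ell$ matrix.

If $x\in O(\ell)\setminus J$, then the compact sets $J$ and $xJ$ are disjoint. Weierstrass approximation and averaging over $J$ give a $J$-invariant polynomial $f$ with $f(x)\ne f(1)$. Thus $J$ is the intersection of the stabilizers of its invariant polynomials. Descending chains of compact Lie groups terminate, so finitely many of these polynomials suffice. Hence $J=L_v$ is the stabilizer of a vector $v$ in a finite direct sum $E$ of spaces of polynomials of bounded degree. The action on $E$ is given by polynomials with rational coefficients.

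Call two vectors of $E$ equivalent if their stabilizers in $L$ are conjugate in $L$. This relation is $K$-definable. It has finitely many classes, say $q$, because a representation of a compact Lie group has finitely many orbit types ([Br], Chapter IV).

The set of $q$-tuples of pairwise inequivalent vectors is nonempty and $K$-definable. It therefore contains a tuple with coordinates in $K$. One entry $v'$ of this tuple is equivalent to $v$. The group $L_{v'}$ is $K$-definable and conjugate to $J$. ∎

**Proof of Lemma 3.4.**

Among real polynomials of degree at most $k$ in the matrix entries, let $U_k$ consist of those whose restriction to $G$ is left $\Gamma$-invariant and right $H$-invariant. Let $I_k\subset U_k$ consist of those that vanish on $G$. Both spaces are $K$-definable, and $F_k=U_k/I_k$ is a finite-dimensional subspace of $C^\infty(M)$. Extend a $K$-basis of $I_k$ to one of $U_k$, and give $F_k$ the resulting basis.

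For $C\in\mathcal S$, put $D_C=-\sum C^{ij}X_iX_j$. The vector fields $x\mapsto xX_i$ are linear, have coefficients in $K$, and are tangent to $G$. So $D_C$ preserves $U_k$ and $I_k$, and the matrix of each $D_{C_\nu}$ on $F_k$ has entries in $K$. Now
$$\Delta=\sum a_\nu D_{C_\nu},\qquad P=\sum(\partial a_\nu)D_{C_\nu}.$$
Hence the matrix of $P$ on $F_k$ is obtained by applying $\partial$ to the matrix of $\Delta$.

Let $E_\lambda$ denote the real $\lambda$-eigenspace of $M$, and let $\Pi_\lambda$ be the $L^2$-orthogonal projection of $F_k$ onto $E_\lambda\cap F_k$. For $p\ge0$, apply $\partial$ to the identity
$$\operatorname{tr}_{F_k}\Delta^{p+1}=\sum_\lambda\dim(E_\lambda\cap F_k)\,\lambda^{p+1}.$$
After division by $p+1$, this gives
$$\sum_\lambda\lambda^p\operatorname{tr}_{F_k}(\Pi_\lambda P)=\sum_\lambda\lambda^p\dim(E_\lambda\cap F_k)\,\partial\lambda.$$
These sums are finite, and the equality holds for every $p\ge0$. By the Vandermonde determinant,
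$$\operatorname{tr}_{F_k}(\Pi_\lambda P)=\dim(E_\lambda\cap F_k)\,\partial\lambda\qquad\text{for each }\lambda.$$

The union of the $F_k$ is dense in $L^2(M)$, by Weierstrass approximation and averaging over $\Gamma\times H$. Since $F_k$ is $\Delta$-invariant, its orthogonal projection to $E_\lambda$ is $E_\lambda\cap F_k$. As $E_\lambda$ is finite-dimensional, it lies in $F_k$ for large $k$. So, for an orthonormal basis $\{f_i\}$ of $E_\lambda$,
$$\sum_i\langle Pf_i,f_i\rangle=(\dim E_\lambda)\,\partial\lambda.$$

Choose $c$ with $-cA\le\partial A\le cA$. Then $|\langle Pf,f\rangle|\le c\langle\Delta f,f\rangle$, and so $|\partial\lambda|\le c\lambda$. Multiplying the last display by $e^{-t\lambda}$ and summing over $\lambda$ completes the proof. ∎

**Proof of Lemma 3.5.**

This is a weak form of the classical volume formula [M], and we include the short argument. We may assume that $L$ is connected. Let $T$ be a maximal torus, of dimension $r$, and let $W$ be the Weyl group.

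The elements of the lattice $\Lambda=\{X\in\mathfrak t:\exp(2\pi X)=1\}$ are simultaneously diagonalizable, with eigenvalues in $i\mathbf Z$. So $B$ is integer valued on $\Lambda$, and $\operatorname{Vol}(T)\in K\cdot\pi^r$. The real roots $\alpha$ are integer valued on $\Lambda$, so their inner products are rational.

Weyl's integration formula on the Lie algebra, applied to $e^{-|X|^2/2}$, gives
$$(2\pi)^{\dim L/2}=\frac{\operatorname{Vol}(L)}{|W|\operatorname{Vol}(T)}\int_{\mathfrak t}e^{-|X|^2/2}\prod_{\alpha>0}\alpha(X)^2\,dX.$$
The integral is $(2\pi)^{r/2}$ times a Gaussian moment. This moment is positive and is an integer polynomial in the inner products of the roots, so it is rational. The lemma follows, and with it Theorem 3.2. ∎

Theorem A is an immediate consequence. Indeed, for a finite quotient we may take $G$ to be the full isometry group of the homogeneous cover. The proof of the next corollary shows that this choice does not affect the difference of the ranks.

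Let $\mathcal C$ be the class of Riemannian manifolds that have a finite homogeneous Riemannian cover. It contains all compact homogeneous manifolds, all closed flat manifolds, and all closed locally homogeneous manifolds with finite fundamental group. For $M\in\mathcal C$, the group $\pi_1(M)$ is virtually abelian, so its rank is defined.

**Corollary 3.6.** *The following are audible in $\mathcal C$:*

(1) *the number $\sum_{i\ge1}(-1)^{i+1}\operatorname{rank}\pi_i(M)$;*

(2) *whether the Euler characteristic $\chi(M)$ vanishes.*

*Moreover, compact connected Lie groups with isospectral left invariant metrics have the same rank.*

**Proof of Corollary 3.6.**

A finite cover of a compact homogeneous manifold is homogeneous, since Killing fields lift. So $M\in\mathcal C$ has a regular homogeneous cover, and $M$ has the form in Theorem 3.2.

The number in (1) and the property in (2) are unchanged by finite covers. We may therefore compute them on $G^0/H^0$, where the superscript denotes the identity component. The rational homotopy of a compact connected Lie group lies in odd degrees, and its total dimension is the rank of the group. By the homotopy sequence of $H^0\to G^0\to G^0/H^0$, the number in (1) equals $\operatorname{rank}G-\operatorname{rank}H$. By the theorem of Hopf and Samelson [HS], $\chi(G^0/H^0)\neq0$ exactly when this difference is zero. Now apply Theorem 3.2. The last assertion is the case $H=\Gamma=1$. ∎

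## §4 Nilmanifolds and Examples

On a nilmanifold, the factors of $\pi$ appear in the eigenvalues rather than in the volume. The same invariant detects them.

**Theorem 4.1.** *If $M=\Gamma\backslash N$ is a two-step Riemannian nilmanifold, then $\delta(M)$ is defined and equals the index of $\mathfrak n$.*

**Proof of Theorem 4.1.**

We use the notation of Proposition 2.6. Let $r_0$ be the maximum of $r(\tau)$ on $\mathfrak n^*$, so that the index is $n-2r_0$. Since $\partial\pi=\pi$, each eigenvalue satisfies
$$\partial\lambda=\big(4\pi^2\partial u+2\pi\,\partial w\big)+2\lambda-2\pi w.\tag{4.2}$$
Step 1 treats the term in parentheses. Steps 2 and 3 treat the last term.

*Step 1.* Put $A_\varepsilon=A+\varepsilon\,\partial A$, and let $P$ be the corresponding operator in Proposition 2.2. Fix $\tau\in\mathcal T$. Primes will denote derivatives at $\varepsilon=0$.

The number $u$ is a rational function of $A$ over $\mathbf Q$, so $\partial u=u'$ by (2.3). The $d_j(\varepsilon)$ are the positive eigenvalues of the Hermitian matrix $iA_\varepsilon^{1/2}\Omega_\tau A_\varepsilon^{1/2}$. By Rellich's theorem, they may be labeled so as to be analytic in $\varepsilon$.

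Apply (2.3) to
$$\operatorname{tr}(A\Omega_\tau)^{2p}=2(-1)^p\sum_jd_j^{2p},\qquad p\ge1.$$
The Vandermonde determinant then gives, for every $d>0$,
$$\sum_{j:\,d_j=d}\partial d_j=\sum_{j:\,d_j=d}d_j'.\tag{4.3}$$

Choose $c$ with $-cA\le\partial A\le cA$. Then $|u'|\le cu$, and the min-max principle gives $|d_j'|\le cd_j$. By (4.3), $|\partial d_j|\le cd_j$ as well. Hence $|\partial\lambda|\le(c+2)\lambda$, and all the series below converge absolutely.

The heat trace on $\mathcal H_\tau$ is
$$Z_\tau(t)=e^{-4\pi^2tu}\prod_j\frac1{2\sinh x_j},\qquad x_j=2\pi td_j.$$
Summing over the eigenvalues on $\mathcal H_\tau$, we obtain
$$\sum_k\big(4\pi^2\partial u+2\pi\,\partial w\big)e^{-t\lambda}
=Z_\tau\Big(4\pi^2\partial u+2\pi\sum_j(\partial d_j)\coth x_j\Big).$$
By (4.3) and the equality $\partial u=u'$, the right side is $-Z_\tau'/t$. By Proposition 2.2(a), this is the trace of $Pe^{-t\Delta}$ on $\mathcal H_\tau$. Summing (4.2) over the whole spectrum therefore gives
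$$tS(t)=t\operatorname{Tr}(Pe^{-t\Delta})+2t\sum\lambda e^{-t\lambda}-t\sum2\pi w\,e^{-t\lambda}.\tag{4.4}$$

*Step 2.* The last sum in (4.4) is
$$t\sum2\pi w\,e^{-t\lambda}=\sum_\tau m(\tau)Z_\tau\sum_{j=1}^{r(\tau)}x_j\coth x_j.$$
We have $0\le x\coth x-1\le x$ for $x>0$.

Let $\mu$ be the restriction of $\tau$ to $[\mathfrak n,\mathfrak n]$. The matrix $\Omega_\tau$ depends linearly on $\mu$, and $|\mu|^2\le u$. Hence $d_j\le c_1\sqrt\lambda$ for every eigenvalue $\lambda$ on $\mathcal H_\tau$, with $c_1$ independent of $\tau$. By (2.1) and the Cauchy–Schwarz inequality,
$$t\sum\sqrt\lambda\,e^{-t\lambda}=O(\sqrt t)\,Z(t).$$
Consequently,
$$t\sum2\pi w\,e^{-t\lambda}=\sum_\tau m(\tau)\,r(\tau)Z_\tau(t)+O(\sqrt t)\,Z(t).\tag{4.5}$$

*Step 3.* We show that the functionals with $r(\tau)<r_0$ contribute $o(Z(t))$ to the heat trace. There are none if $\mathfrak n$ is abelian, so assume that $q=\dim[\mathfrak n,\mathfrak n]>0$.

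The manifold $M$ is a principal $q$-torus bundle over a flat torus $\bar M$ of dimension $n-q$. The characters of the fiber are indexed by a lattice of functionals $\mu$. On the $\mu$-isotypic subspace of $L^2(M)$, we have $\Delta=\nabla^*\nabla+4\pi^2|\mu|^2$, where $\nabla$ is a unitary connection on a line bundle over $\bar M$.

Kato's inequality [HSU] bounds the heat trace of $\nabla^*\nabla$ by that of the Laplacian on functions on $\bar M$. So the heat trace on the $\mu$-isotypic subspace is at most
$$c_2\,t^{-(n-q)/2}e^{-4\pi^2t|\mu|^2},\qquad 0<t\le1.$$

The condition $r(\tau)<r_0$ places $\mu$ in the zero set of a fixed nonzero polynomial, namely a minor of $\Omega_\tau$ of size $2r_0$. That set contains $O(R^{q-1})$ lattice points of norm at most $R$, for $R\ge1$. The total contribution of these $\mu$ is therefore $O(t^{-(n-1)/2})=o(Z(t))$.

It follows that (4.5) equals $(r_0+o(1))Z(t)$. By (4.4), (2.1) and Proposition 2.2(b),
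$$\lim_{t\to0}\frac{tS(t)}{Z(t)}=\frac12\operatorname{tr}(A^{-1}\partial A)+n-r_0.$$
By (2.5), $\partial\operatorname{Vol}(M)/\operatorname{Vol}(M)=-\frac12\operatorname{tr}(A^{-1}\partial A)$. Hence $\delta(M)=n-2r_0$. ∎

**Proposition 4.6.** *The dimension of $[\mathfrak n,\mathfrak n]$ is audible among two-step Riemannian nilmanifolds.*

The proof is in the Appendix. The first Betti number of $\Gamma\backslash N$ is $n-\dim[\mathfrak n,\mathfrak n]$, so Theorem 4.1 and Proposition 4.6 give Theorem B. The degree of polynomial growth of $\Gamma$ is $n+\dim[\mathfrak n,\mathfrak n]$, so it is audible in this class too.

### Example I

The simply connected groups $G_2$ and $SU(3)\times SU(2)\times SU(2)$ both have dimension $14$, and their ranks are $2$ and $4$. No left invariant metric on one is isospectral to a left invariant metric on the other. The same holds for $SU(11)$ and $SO(16)$, which have dimension $120$ and ranks $10$ and $8$.

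### Example II

In dimension six, $\delta(S^3\times S^3)=2$. On the other hand, $\delta$ vanishes on $S^6$, $\mathbf{CP}^3$, $S^2\times S^4$ and $SU(3)/T^2$. So no homogeneous metric on $S^3\times S^3$ is isospectral to a homogeneous metric on any of these four manifolds.

### Example III

An, Yu and Yu [AYY] showed that, for suitable embeddings of the subgroups, the normal homogeneous spaces
$$SU(4k+2)/U(2k+1)\qquad\text{and}\qquad SU(4k+2)/\big(Sp(k)\times SO(2k+2)\big)$$
are isospectral for $k\ge1$. Both have $\delta=2k$, but their second homotopy groups have ranks $1$ and $0$. Thus the alternating sum in Corollary 3.6 cannot be replaced by its individual terms.

### Example IV

A two-step nilpotent Lie algebra with one-dimensional derived algebra is the direct sum of a Heisenberg algebra and an abelian algebra $\mathbf R^l$. Its index is $l+1$. By Theorem B, a two-step nilmanifold isospectral to a nilmanifold with this Lie algebra has the same Lie algebra. In particular, a two-step nilmanifold isospectral to a Heisenberg manifold is a Heisenberg manifold.

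## Appendix: The dimension of the derived algebra

We show that the heat invariants of a two-step nilmanifold determine the heat kernel of its universal cover on the diagonal, for all time. The decay of this kernel then gives the dimension of the derived algebra.

**Proof of Proposition 4.6.**

Let $\mathfrak z=[\mathfrak n,\mathfrak n]$ and $q=\dim\mathfrak z$. For $\eta\in\mathfrak z^*$, consider the skew form $\eta([\cdot,\cdot])$ on the orthogonal complement of $\mathfrak z$. Let $d_1(\eta)\ge\dots\ge d_b(\eta)\ge0$, with $b=\lfloor(n-q)/2\rfloor$, be the coefficients of its normal form in an orthonormal basis. These functions are continuous and homogeneous of degree one. The form is nonzero when $\eta\ne0$, so there is a constant $c>0$ with
$$c^{-1}|\eta|\le d_1(\eta)\le c|\eta|.\tag{A.1}$$

*Step 1.* Let $p_t$ be the heat kernel of $N$, and put $\varphi(x)=x/\sinh x$. Fourier transformation in $\mathfrak z$ turns $\Delta$ into a Laplacian with constant magnetic field, plus the constant $|\eta|^2$. Mehler's formula (see [Ga], [Cy]) gives
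$$p_t(e,e)=(4\pi t)^{-(n-q)/2}(2\pi)^{-q}\int_{\mathfrak z^*}e^{-t|\eta|^2}\prod_j\varphi\big(td_j(\eta)\big)\,d\eta.$$
Thus $p_t(e,e)=(4\pi t)^{-n/2}F(t)$, where
$$F(t)=\pi^{-q/2}\int_{\mathfrak z^*}e^{-|\eta|^2}\prod_j\varphi\big(\sqrt t\,d_j(\eta)\big)\,d\eta.\tag{A.2}$$
When $q=0$, this reads $F=1$.

The small-time expansion of the heat kernel is local. Therefore
$$Z(t)=(4\pi t)^{-n/2}\operatorname{Vol}(M)\,F(t)+O(t^\infty).$$
So the spectrum determines the asymptotic expansion of $F$ at $t=0$.

*Step 2.* We show that this expansion determines $F$. Let $\xi_1,\xi_2,\dots$ be independent exponential random variables of mean one, and put $\sigma=\sum_l\xi_l/(\pi l)^2$. Euler's product gives the classical identity (see [BPY])
$$\mathbf E\,e^{-x^2\sigma}=\prod_l\Big(1+\frac{x^2}{\pi^2l^2}\Big)^{-1}=\varphi(x).$$
The same product shows that $\mathbf E\,e^{s\sigma}<\infty$ for $s<\pi^2$.

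Take independent copies $\sigma_1,\dots,\sigma_b$ of $\sigma$. Let $\eta$ be independent of them, with density $\pi^{-q/2}e^{-|\eta|^2}$. Then (A.2) becomes
$$F(t)=\mathbf E\,e^{-tY},\qquad Y=\sum_jd_j(\eta)^2\sigma_j\ge0.$$

By (A.1), $Y\le c^2|\eta|^2\sum_j\sigma_j$. The variables $|\eta|^2$ and $\sum_j\sigma_j$ are independent, and each has a finite exponential moment. Hence there is a constant $C$ with
$$\mathbf E\,Y^k\le C^k(k!)^2\qquad\text{for all }k\ge1.$$
The coefficients of the expansion of $F$ are $(-1)^k\,\mathbf E\,Y^k/k!$. So the spectrum determines all the moments of $Y$.

Carleman's criterion [ST] states that a probability measure on $[0,\infty)$ whose moments $m_k$ satisfy $\sum_km_k^{-1/(2k)}=\infty$ is the only measure on $[0,\infty)$ with those moments. Our bound implies this condition. Hence isospectral two-step nilmanifolds give the same distribution of $Y$, and so the same function $F$.

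*Step 3.* Rescaling $\eta$ in (A.2) gives
$$t^{q/2}F(t)=\pi^{-q/2}\int_{\mathfrak z^*}e^{-|\eta|^2/t}\prod_j\varphi\big(d_j(\eta)\big)\,d\eta.$$
By (A.1), the product in the integrand decays exponentially in $|\eta|$. The right side therefore has a finite positive limit as $t\to\infty$. Hence
$$q=-2\lim_{t\to\infty}\frac{\log F(t)}{\log t},$$
and $q$ is determined by the spectrum. ∎
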